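# The derived category of the moduli space of rank three bundles on a curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M_3$ be the moduli space of stable rank three bundles with fixed determinant of degree prime to three on a curve of genus $g\ge2$. We construct a full semiorthogonal decomposition of $D^b(M_3)$. Its components are derived categories of products of symmetric powers and the Jacobian of the curve.

## 1. Introduction

Let $C$ be a smooth complex projective curve of genus $g\ge2$. Put $\gamma=g-1$ and $C_k=\operatorname{Sym}^kC$. Let $M_r$ be the moduli space of stable rank $r$ bundles with a fixed determinant of degree prime to $r$.

**Previous results.** Tevelev and Torres [TT], and independently Xu and Yau [XY], constructed a semiorthogonal sequence in $D^b(M_2)$ with components $D^b(C_{\gamma-|i|})$, $|i|\le\gamma$. Tevelev [Te] proved that it is full, completing the proof of the conjecture of Narasimhan and Belmans–Galkin–Mukhopadhyay. Sink and Tevelev [ST] treated even degree.

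For $r\ge3$ only partial decompositions were known [BM, LM1, LM2]. The largest is due to Xu [Xu]. In rank three it has one component $D^b(C_{k_1}\times C_{k_2})$ when $k_1+2k_2\le3\gamma$ and $2k_1+k_2\le3\gamma$, and a second when both inequalities are strict. Its complement was left undetermined.

Lee and Moon [LM1, Conjecture 1.2] conjectured that $D^b(M_r)$ has a decomposition whose indecomposable components are derived categories of products of symmetric powers and Jacobians. For $r=3$, Gómez and Lee [GL] predicted the components from a motivic formula.

**Theorem 1.** *For every curve $C$ of genus $g\ge2$, the category $D^b(M_3)$ has a semiorthogonal decomposition whose components are exactly:*

- *one copy of $D^b(C_{\gamma-|i|}\times C_{\gamma-|j|})$ for each $(i,j)\in\mathbb Z^2$ with $|i|,|j|\le\gamma$;*
- *$2m^2$ copies of $D^b(\operatorname{Jac}C\times C_{\gamma-m})$ for each $1\le m\le\gamma$.*

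*In particular, there is no residual or phantom component.*

This extends both the main theorem of [TT] and its completion [Te] to rank three. To my knowledge it is the first full decomposition in a rank greater than two. The components are indecomposable by Lin's paracanonical criterion [Li], so the Lee–Moon conjecture holds in rank three. For $g=2$ the components are four points, four copies of $C$, one $C\times C$ and two Jacobians. Two of the points and both Jacobians are missing from [Xu].

Our list is the Gómez–Lee list after each $C_k$ with $k\ge g$ is split by Toda's formula (5.1). I do not prove that the components can be regrouped into their unsplit blocks, and I make no claim for $r\ge4$.

**Method and credit.** Sections 2–5 construct the components, Sections 6–7 prove fullness, and Section 8 counts. The main new tool is Theorem 6.2, a vanishing criterion obtained from the determinant of a map between two bundles.

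We use the tensor bundles of [TT, LN], Thaddeus's stratification of pairs [Th], and the local cohomology method of [TW, HL]. Proposition 4.1 is a version of Xu's decomposition of the moduli stack; we prove it directly because we need explicit kernels. Describing the diagonal through $R\mathrm{Hom}(F,E)$ goes back to Beauville [Be]. Proposition 6.1 was suggested by the Cauchy identity for current algebras [FKM].

## 2. Conventions and tools

All functors are derived, and $\mathrm{Hom}$ means $R\mathrm{Hom}$. Subcategories are generated using shifts, cones and direct summands. In $\langle\mathcal A,\mathcal B\rangle$ we have $\mathrm{Hom}(\mathcal B,\mathcal A)=0$.

Fix a line bundle $\Lambda$ of degree $d$ with $3\nmid d$. Let $\mathfrak B$ be the smooth stack of rank three bundles $E$ with an isomorphism $\det E\cong\Lambda$. Its stable locus $\mathfrak M$ is a $\mu_3$-gerbe over $M_3$. Write $\mathfrak B_r$ for the analogous stack in rank $r$, with any determinant.

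For families on $C$ put $[G,E]=R\mathrm{Hom}_C(G,E)$, and let $\mathcal L=(\det R\Gamma(C,E))^{-1}$. Since determinants are fixed, the standard formulas give
$$\det[G,E]\cong\det[E,G]\cong\mathcal L^{-\operatorname{rk}G},\qquad \det[F,E]\cong\mathcal L^{-3}\boxtimes\mathcal L^{-3},\qquad \omega_{\mathfrak M}\cong\mathcal L^{-6}.\tag{2.1}$$
Here $G$ is a fixed bundle and $(E,F)$ varies in $\mathfrak B\times\mathfrak B$.

The stack $\mathfrak B_r$ has finite type open substacks with complements of arbitrarily large codimension. So each cohomology group of a complex of bounded Tor-amplitude is computed on one of them, and base change and the projection formula hold. We check vanishing of direct images on geometric fibres. The vanishing results used in this way hold over any algebraically closed field of characteristic zero.

### Tautological objects and weights

Let $\mathcal T\subset\operatorname{Perf}(\mathfrak B_r)$ be generated by the objects $R\Gamma(C^m,\xi\otimes E^{\boxtimes m})$, for $m\ge0$ and $\xi\in D^b(C^m)$. Its objects are called *tautological*. It is closed under tensor products and duals.

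Suppose $E=L\oplus G$ with $L$ a line bundle. The *$L$-weights* of $Y$ at $E$ are the weights of the automorphisms $(t^{r-1},t^{-1})$ on the cohomology of the fibre of $Y$. Let $P^n\subset\mathcal T$ consist of the objects all of whose $L$-weights, at all such bundles, are $\ge-n$. Define $Q^n$ by requiring all $L$-weights to be $\le n$.

In rank three put
$$c(L)=3\deg L-d\ne0.$$
We write $c=c(L)$ and $\varepsilon=\operatorname{sign}c$ when $L$ is understood. The $L$-weight of $\mathcal L$ is $-c$.

A torus weight at $L_1\oplus L_2\oplus L_3$ is recorded as its triple of $L_i$-weights, whose sum is zero. Every bundle specializes to a sum of line bundles. By semicontinuity, weight bounds can be checked at such sums, and a perfect complex with no torus weights is zero. In rank three,
$$P^m\otimes P^n\subset P^{m+n},\quad (P^n)^\vee=Q^n,\quad P^n\subset Q^{2n},\quad Q^n\subset P^{2n},\quad \operatorname{Sym}^n[G,E]\in P^n.$$

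There are two symmetries, which take objects for $\Lambda^{-1}$ to objects for $\Lambda$.

- The *mirror* $\sigma Y(E)=Y(E^\vee)$ fixes $\mathcal L$ and exchanges $P^n$ and $Q^n$. It turns a weight $w$ at $c$ into $-w$ at $-c$.
- The contravariant functor $Y^\dagger=(\sigma Y)^\vee$ inverts $\mathcal L$ and preserves torus weights. It turns a weight $w$ at $c$ into $w$ at $-c$.

### Three tools

**The zero section.** Let $V$ be perfect of amplitude $[0,1]$ and rank $-N$. Let $\mathbb V^\circ$ be the complement of the zero section in its derived total space. Local cohomology along the zero section gives the Eagon–Northcott triangles
$$\det V\otimes\operatorname{Sym}^{N-j}V[N]\longrightarrow\operatorname{Sym}^j(V^\vee)\longrightarrow\mathcal O(\mathbb V^\circ)_j.\tag{2.2}$$
Negative symmetric powers are zero. If $V[1]$ is a vector bundle, the first arrow is an isomorphism.

**Negative powers of $\mathcal L$.** The following fact is known [TW, Xu].

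**Lemma 2.1.** *If $r\ge2$, $k>0$ and $Y\in\mathcal T$, then $R\Gamma(\mathfrak B_r,\mathcal L^{-k}\otimes Y)=0$.*

*Proof.* It suffices to treat $Y=E_{x_1}\otimes\dots\otimes E_{x_m}$. Choose $n$ other points, and consider modifications $E\subset E'$ of length one at each of them. This stack is a $(\mathbb P^{r-1})^n$-bundle over the stack of $E$, and also over the stack of $E'$. On the fibres of the second projection, $Y$ is trivial and $\mathcal L$ is $\mathcal O(1,\dots,1)$. So the cohomology lies in degrees $\ge n$, for every $n$. ∎

**Local cohomology.** Let $\mathfrak S$ be a smooth closed substack of a smooth stack, with normal bundle $N$. Suppose $\mathfrak S$ is a tower of vector bundle stacks over a *centre* $\mathfrak Z$, with relative tangent complex $U$ along the zero section. Suppose a central cocharacter of $\mathfrak Z$ has positive weights on $U$ and negative weights on $N$.

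Then the local cohomology of a perfect complex $Y$ along $\mathfrak S$ has a finite filtration whose graded pieces are shifts of
$$R\Gamma\big(\mathfrak Z,\;Y\otimes\det N\otimes\operatorname{Sym}^iN\otimes\operatorname{Sym}^{i'}(U^\vee)\big),\qquad i,i'\ge0.\tag{2.3}$$
One filters by order of pole and then by polynomial degree; see [TW, HL]. A piece vanishes if some central cocharacter has no zero weight on the complex inside it.

## 3. Cohomology on the stable locus

For $Z\in\mathcal T$ consider the following condition on its $L$-weights $w$ at $L\oplus G$:
$$\varepsilon w<(3-k)|c|+6\gamma.\tag{$*_k$}$$
Call $L\oplus G$ *separated* if either $c>0$ and $\mu_{\max}(G)<d/3$, or $c<0$ and $\mu_{\min}(G)>d/3$.

**Lemma 3.1.**

(a) *If $(*_k)$ holds at all separated $L\oplus G$, then $R\Gamma(\mathfrak B,\mathcal L^{-k}Z)=R\Gamma(\mathfrak M,\mathcal L^{-k}Z)$.*

(b) *Let $k\in\{2,3\}$. If $(*_k)$ holds whenever $c>0$, or whenever $c<0$, then $R\Gamma(\mathfrak M,\mathcal L^{-k}Z)=0$.*

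(c) *We have $R\Gamma(\mathfrak M,\mathcal L^{-k}Z)=0$ if $k\in\{2,4\}$ and $Z$ lies in $P^{6\gamma}$ or $Q^{6\gamma}$. The same holds if $k=3$ and $Z$ lies in $P^{6\gamma-1}$ or $Q^{6\gamma-1}$.*

*Proof.* (a) Apply (2.3) to the unstable Harder–Narasimhan strata. Each centre consists of separated bundles $L\oplus G$, with $L$ the first or last graded piece. When there are three pieces, choose the first if the middle one has degree $<d/3$, and the last otherwise.

Multiply all $L$-weights by $\varepsilon$. Then $N$ and $U^\vee$ have weights $\le0$, and $\det N$ has weight $-3(2\gamma+|c|)$. By $(*_k)$, all weights in (2.3) are negative.

(b) Using $\sigma$, assume the condition for $c>0$. The preceding argument handles every stratum whose first graded piece is a line bundle.

Each remaining centre consists of bundles $G\oplus L'$ with $G$ semistable of slope $>d/3$. It is open in the stack $\mathfrak Z'$ of all such sums with the same degrees, which is a family of stacks $\mathfrak B_2$. Each complex in (2.3) extends to $\mathfrak Z'$, using $N=[G,L'][1]$ and $U=[L',G][1]$. On each fibre it is a tautological object twisted by $\mathcal L^{1-k}$, since $\det N$ contributes $\mathcal L$. By Lemma 2.1 it has no cohomology on $\mathfrak Z'$.

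It remains to check that the unstable strata of $\mathfrak Z'$ contribute nothing. At their centres $G=L\oplus L''$, where $L$ is destabilizing, so $c(L)>0$. The determinants of the two normal complexes together have $L$-weight $-3(2\gamma+c(L))$. All the symmetric powers have weights $\le0$. So $(*_k)$ again makes every weight negative.

(c) This follows from (b) and Serre duality. ∎

## 4. The tautological category

### Pairs

Let $r\in\{2,3\}$ and fix a line bundle $L$. Let $\mathbb V$ be the derived stack of pairs $(E,s:L\to E)$ modulo $\operatorname{Aut}L$. Let $\chi$ be the standard character of $\operatorname{Aut}L$. Then
$$R\Gamma(\mathbb V,Y\otimes\chi^{-u})=R\Gamma\big(\mathfrak B_r,\operatorname{Sym}^u([L,E]^\vee)\otimes Y\big).$$
For coefficients generated by the objects $Y\otimes\chi^u$ with $Y\in\mathcal T$, removing the locus $s=0$ does not change cohomology. This follows from (2.1), (2.2) and Lemma 2.1.

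The locus $s\ne0$ is smooth, because $H^1(\operatorname{ad}E)\to H^1(L^{-1}E)$ is surjective there. Stratify it by the degree $\ell$ of the zero divisor $D$ of $s$. The $\ell$-th stratum parametrizes extensions $0\to L(D)\to E\to G\to0$. Its centre consists of the split extensions and, apart from $\operatorname{Aut}L$, is a family of stacks $\mathfrak B_{r-1}$ over $C_\ell$. Formula (2.3) applies with
$$N=H^0(G\otimes L^{-1}|_D),\qquad U=[G,L(D)][1].\tag{4.1}$$
Both $N$ and $U^\vee$ have weight $-r$. The weight of $\det N$ is $-r(r-1)\ell$, and that of $\chi$ is $r-1$.

### Standard objects

Return to rank three. For $\lambda=(k_1,k_2)\in\mathbb Z_{\ge0}^2$ put
$$C_\lambda=C_{k_1}\times C_{k_2},\qquad p(\lambda)=k_1+2k_2,\qquad q(\lambda)=2k_1+k_2.$$
Identify $\lambda$ with the dominant torus weight $(q,p-q,-p)$, and order torus weights lexicographically. Define $\mathcal T_{\le\lambda}$ and $\mathcal T_{<\lambda}$ by the corresponding bound on all torus weights.

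For a bundle $V$ on $C$, let $V^{(k)}$ be the $S_k$-invariant direct image of $V^{\boxtimes k}$ on $C_k$. Let $\delta_k$ be the anti-invariant direct image of $\mathcal O_{C^k}$.

On $C^{k_1}\times C^{k_2}$, start with $E^{\boxtimes k_1}\boxtimes(E^\vee)^{\boxtimes k_2}$. For each matching of $i$ factors $E$ with $i$ factors $E^\vee$, restrict to the corresponding diagonal and omit the matched factors. These sheaves form a complex, with alternating sums of contractions as differentials. Its invariant direct image $W_\lambda$ on $C_\lambda\times\mathfrak B$ has terms
$$W^i_\lambda=\iota_{i*}\big(E^{(k_1-i)}\boxtimes(E^\vee)^{(k_2-i)}\boxtimes\delta_i\big),\qquad \iota_i(D_1,D_2,D)=(D_1+D,D_2+D).\tag{4.2}$$
Define $\Delta_\lambda(\xi)=R\Gamma(C_\lambda,\xi\otimes W_\lambda)$. This object lies in $P^{p(\lambda)}\cap Q^{q(\lambda)}\cap\mathcal T_{\le\lambda}$, and its terms with $i>0$ lie in $\mathcal T_{<\lambda}$.

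**Proposition 4.1.** *The functor $\Delta_\lambda:D^b(C_\lambda)\to\mathcal T$ is fully faithful, and $\mathcal T_{\le\lambda}=\langle\mathcal T_{<\lambda},\operatorname{im}\Delta_\lambda\rangle$. The images with $p(\lambda)\le n$ generate $P^n$.*

*Proof.* Let $F=L_1\oplus L_2\oplus L_3\in\mathfrak B$ and $\xi_F=(L_1^{-1})^{(k_1)}\boxtimes L_3^{(k_2)}$. We claim that for $Y\in\mathcal T_{\le\lambda}$ the map
$$\mathrm{Hom}(\Delta_\lambda\xi_F,Y)\longrightarrow Y(F)_\lambda\tag{4.3}$$
is an isomorphism. This map restricts a morphism to $F$ and evaluates it on $1\in R\Gamma(C_\lambda,\mathcal O)=(\Delta_\lambda\xi_F)(F)_\lambda$.

By the Künneth formula, $(\Delta_\lambda\xi_F)^\vee$ is the part of bidegree $(k_1,k_2)$ in the Koszul algebra of the composition
$$[L_1,E]\times[E,L_3]\to[L_1,L_3].$$
So the left side of (4.3) is the cohomology, on the stack of pairs $s:L_1\to E$, of
$$\operatorname{Sym}^{k_2}\big([\operatorname{cone}s,L_3]^\vee\big)\otimes Y\otimes\chi^{-k_1}.$$
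On the $\ell$-th centre, $\operatorname{cone}s=G\oplus L_1(D)|_D$. The torsion summand contributes exterior powers of an $\ell$-dimensional space of weight $2$. Hence the weights of the coefficient are at most
$$(-k_2+3\ell)+q(\lambda)-2k_1=3\ell.$$
Since $\det N$ has weight $-6\ell$, only the piece of (2.3) with $\ell=i=i'=0$ survives. Using $[G,L_3]=[L_2,G]$, this piece is
$$R\Gamma\big(\mathfrak B_2,\operatorname{Sym}^{k_2}([L_2,G]^\vee)\otimes Y(L_1\oplus G)_{q(\lambda)}\big).$$
The last factor has rank two weights $\le k_2$. Stratifying the pairs $L_2\to G$, again only $\ell=i=i'=0$ survives. This proves (4.3).

The objects $\xi_F$ include all powers of an ample line bundle, so they generate $D^b(C_\lambda)$. Taking $Y=\Delta_\lambda\xi$ in (4.3) gives full faithfulness. It also shows that the right orthogonal of the image in $\mathcal T_{\le\lambda}$ is $\mathcal T_{<\lambda}$. Finally, $\mathrm{Hom}(\Delta_\lambda(-),Y)$ is finite-dimensional, hence representable [BV]. This gives the decomposition.

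The largest torus weight of a nonzero object is dominant, and each $\lambda$ has finitely many dominant predecessors. The last assertion follows by induction. ∎

For $Y\in\mathcal T_{\le\lambda}$, call its image in $\mathcal T_{\le\lambda}/\mathcal T_{<\lambda}\cong D^b(C_\lambda)$ its *leading term*. We record three consequences.

1. Put $\nabla_\lambda\xi=\big(\Delta_\lambda(\xi^\vee\otimes\omega_{C_\lambda}[k_1+k_2])\big)^\dagger$. Then $\mathrm{Hom}(\mathcal T_{<\lambda},\nabla_\lambda\xi)=0$. Its leading term is $\xi$, because the natural map $V^{(k)}\to((V^\vee)^{(k)})^\vee$ is an isomorphism on extreme weights.
2. If $Y$ and $Y'$ have leading terms $\xi$ and $\xi'$, then $Y\otimes Y'$ has leading term $\operatorname{add}_*(\xi\boxtimes\xi')$, where $\operatorname{add}:C_\lambda\times C_{\lambda'}\to C_{\lambda+\lambda'}$ adds divisors. Indeed, $\operatorname{add}^*V^{(k+k')}\to V^{(k)}\boxtimes V^{(k')}$ is an isomorphism on extreme weights.
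3. Tautological objects have finite-dimensional cohomology on $\mathfrak B$. Indeed, $R\Gamma(\mathcal O)=\mathbb C$ and $R\Gamma(\nabla_\lambda\xi)=0$ for $\lambda\ne0$.

## 5. The semiorthogonal sequence

### Jacobian pieces

Fix $x_0\in C$ and put $\mathcal O(1)=\mathcal O(x_0)^{(k)}$ on $C_k$. Modulo pullbacks from $\operatorname{Pic}^k$, we have $A^{(k)}\equiv\mathcal O(\deg A)$ for a line bundle $A$, and $\omega_{C_k}\equiv\mathcal O(\gamma-k)$.

We use Toda's theorem [To, Corollary 5.11] in the form given by Jiang and Leung [JL]. For $k=\gamma+x$ with $x>0$, and any integer $e$,
$$D^b(C_k)=\big\langle\Sigma_e,\;D^b(\operatorname{Pic}^k)(e+1),\;\dots,\;D^b(\operatorname{Pic}^k)(e+x)\big\rangle.\tag{5.1}$$
Here $\Sigma_e$ is the image of a fully faithful functor from $D^b(C_{\gamma-x})$. Its kernel is the structure sheaf of $\{(D,D'):D+D'\in|K_C|\}$, twisted by $\mathcal O(e)$ from $C_k$. If $x>\gamma$, then $\Sigma_e=0$.

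For $\lambda=(k_1,k_2)$ put
$$x=k_1-\gamma,\qquad a=q(\lambda)-3\gamma,\qquad\text{so that}\qquad 3x=2a+3\gamma-p(\lambda).$$
Suppose $x>0$. For $c\equiv-d\pmod3$, let $J_c\subset D^b(C_\lambda)$ be the copy of $D^b(\operatorname{Pic}^{k_1}\times C_{k_2})$ twisted by $\mathcal O(-(c+d)/3)$ on the first factor. In (5.1), $c$ decreases from left to right. The Serre functor takes $J_c$ to $J_{c+3x}$.

By Mukai's equivalence, the objects $(L^{-1})^{(k_1)}\boxtimes\xi'$ with $c(L)=c$ form a spanning class of $J_c$. Each property of $J_c$ needed below says that a Fourier–Mukai functor vanishes on it. The functor is a weight space, a cohomology complex, or a projection away from an admissible subcategory. It therefore suffices to check spanning objects.

**Lemma 5.1.** *Let $c>0$ and $\nu=p(\lambda)+c-a$. Each spanning object of $\Delta_\lambda(J_c)$ is an iterated extension of objects $A\in P^{p(\lambda)}$ with the following properties.*

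- *On $\mathfrak M$ we have $A\cong\mathcal L\otimes B$ for some $B\in Q^\nu$.*
- *If $c'=c(L')<0$, then $A$ has $L'$-weights $\le\nu+|c'|$, and $B$ has $L'$-weights $\ge-p(\lambda)-|c'|$.*

*The same holds for $\nabla_\lambda(J_{3x-c})$, with $\mathcal L^{-1}$ in place of $\mathcal L$ and $c'>0$ in place of $c'<0$.*

*Proof.* By (4.2) we may take $A=\operatorname{Sym}^u[L,E]\otimes Y$, where $u=k_1-i$ and $Y\in Q^{k_2-i}$. On $\mathfrak M$, the complex $[L,E][1]$ is a vector bundle of rank $3\gamma+c$. So (2.2) gives, up to shift,
$$B=\operatorname{Sym}^m([L,E]^\vee)\otimes Y,\qquad m=3\gamma+c-u.$$
If $c'<0$, then $[L,L']$ lies in degree one and has dimension $h$, where $3h=u+m+|c'|$. Thus $\operatorname{Sym}^u[L,E]$ has weights $\le3h-u=m+|c'|$. Likewise $\operatorname{Sym}^m([L,E]^\vee)$ has weights $\ge m-3h=-u-|c'|$.

The weights of $Y$ lie in $[-2(k_2-i),k_2-i]$, and $m+k_2-i=\nu$. This gives the bounds. The last assertion follows by applying $\dagger$. ∎

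### Windows

Define $\mathcal W^\pm\subset\mathcal T$ by the following conditions on all $L$-weights:
$$\mathcal W^+:\ \varepsilon w<3\gamma+|c|,\qquad\qquad \mathcal W^-:\ \varepsilon w\ge-3\gamma-|c|.$$
Both are preserved by $\sigma$. Put $\mathcal W=\mathcal W^+\cap\mathcal W^-$.

Assume $p(\lambda)\le3\gamma$. If $a\ge0$, call an index $c$ with $0<c<3x$

- *rising* if $c\le a$;
- *middle* if $a<c\le3x-a$;
- *falling* if $c>3x-a$.

The corresponding *piece* is $\Delta_\lambda(J_c)$ in the first two cases and $\nabla_\lambda(J_c)$ in the third. Middle indices occur only when $p(\lambda)<3\gamma$.

If $a\le0$, put $K_\lambda=D^b(C_\lambda)$. If $a>0$, let $K_\lambda$ be the right orthogonal of the $J_c$ with $-a<c\le a$. In the latter case, (5.1) and Serre duality give
$$K_\lambda=\langle D^b(C_{\gamma-x}\times C_{k_2}),\ J_c\ (c\text{ middle})\rangle,\tag{5.2}$$
$$D^b(C_\lambda)=\langle J_c\ (c\text{ falling}),\ K_\lambda,\ J_c\ (c\text{ rising})\rangle.\tag{5.3}$$

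**Lemma 5.2.** *Let $p(\lambda)\le3\gamma$.*

(a) *We have $\Delta_\lambda(K_\lambda)\subset\mathcal W$.*

(b) *Let $Y\in\mathcal T_{\le\lambda}$ have leading term $\xi$. If $Y\in\mathcal W^+$, then $\mathrm{Hom}(J_c,\xi)=0$ for rising $c$. If $Y\in\mathcal W^-$, then $\mathrm{Hom}(\xi,J_c)=0$ for falling $c$.*

*Proof.* (a) All weights lie in $[-3\gamma,3\gamma+a]$, so assume $a>0$. Let $\xi\in K_\lambda$. At $L\oplus G$, decompose (4.2) according to the number $k_1-n$ of factors $L$ in the tensor power of $E$. Such a summand has weights $\le3\gamma+a-3n$. It can violate the bounds only if $0<c\le a-3n$, or if $c<0$ and $|c|<a-3n$. In either case, the indices $c,c-3,\dots,c-3n$ lie in $(-a,a]$.

The contribution of this summand is computed by first integrating $\xi\otimes L^{(k_1)}$ over the subvarieties $D+C_{k_1-n}$ with $\deg D=n$. By Koszul complexes, their structure sheaves are generated by the line bundles $\mathcal O(-D')^{(k_1)}$ with $0\le D'\le D$. The integrals therefore vanish by the definition of $K_\lambda$.

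(b) The weight $3\gamma+a$ is forbidden in $\mathcal W^+$ when $0<c\le a$, and in $\mathcal W^-$ when $-a<c<0$. Apply (4.3), together with Serre duality in the second case. ∎

For $n\in\{3\gamma-1,3\gamma\}$, let $\mathcal K^n$ be generated by the $\Delta_\lambda(K_\lambda)$ with $p(\lambda)\le n$. Let $\mathcal E^n$ be generated by the middle pieces with $q(\lambda)>n$. Define $\mathcal H_j\subset\mathcal W$ to be generated by
$$\begin{cases}\mathcal K^{3\gamma}\ \text{ and }\ \sigma\mathcal E^{3\gamma}&\text{if } j\equiv-1,0,1\pmod6,\\ \sigma\mathcal K^{3\gamma-1}\ \text{ and }\ \mathcal E^{3\gamma-1}&\text{if } j\equiv2,3,4\pmod6.\end{cases}$$
The mirror exchanges $\Delta_{(k_1,k_2)}$ and $\Delta_{(k_2,k_1)}$. So in each line the two parts involve disjoint sets of weights $\lambda$. Proposition 4.1, (5.1) and (5.2) then decompose $\mathcal H_j$ into derived categories of smooth projective varieties.

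Let $\mathcal A_j\subset D^b(\mathfrak M)$ be the restriction of $\mathcal L^j\otimes\mathcal H_j$.

**Proposition 5.3.** *Restriction to $\mathfrak M$ is fully faithful on $\mathcal H_j$, so $\mathcal A_j$ is admissible. Moreover, $\mathrm{Hom}(\mathcal A_{j+k},\mathcal A_j)=0$ for $1\le k\le5$.*

*Proof.* Take generators $X\in\mathcal H_{j+k}$ and $Y\in\mathcal H_j$, and put $Z=X^\vee\otimes Y$. Since $X,Y\in\mathcal W$, the object $Z$ satisfies $(*_1)$ and hence $(*_0)$. Lemmas 3.1(a) and 2.1 give full faithfulness and the case $k=1$.

For $k=2$, note that $X$ lies in $P^{3\gamma}$ or $Q^{3\gamma}$. Then $Z$ satisfies $(*_2)$ for $c>0$ or for $c<0$, respectively, and Lemma 3.1(b) applies. Serre duality gives $k=4,5$.

For $k=3$, Serre duality lets us assume $j\equiv-1,0,1$. Middle indices have $\nu\le3\gamma$. By Lemma 5.1, on $\mathfrak M$ we may therefore replace $\mathcal E^n$ by $\mathcal LQ^{3\gamma}$ and $\sigma\mathcal E^n$ by $\mathcal LP^{3\gamma}$. The four cases for $\mathcal L^{-3}Z$ reduce to the following.

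| | $Y\in\mathcal K^{3\gamma}$ | $Y\in\sigma\mathcal E^{3\gamma}$ |
|---|---|---|
| $X\in\sigma\mathcal K^{3\gamma-1}$ | $\mathcal L^{-3}P^{6\gamma-1}$ | $\mathcal L^{-2}P^{6\gamma}$ |
| $X\in\mathcal E^{3\gamma-1}$ | $\mathcal L^{-4}P^{6\gamma}$ | $\mathcal L^{-3}Q^{6\gamma-1}$ |

All four have no cohomology by Lemma 3.1(c). ∎

## 6. The determinant and a vanishing criterion

On pairs $(E,F)\in\mathfrak B\times\mathfrak B$ consider the graded algebra
$$R=\bigoplus_jR_j,\qquad R_j=\operatorname{Sym}^j([F,E]^\vee).$$
The morphism $\det:[F,E]\to R\Gamma(C,\mathcal O)$ of derived total spaces makes $R$ an algebra over
$$S=\operatorname{Sym}\big(R\Gamma(C,\mathcal O)^\vee\big)=\mathbb C[t]\otimes\Omega.$$
Here $t$ is evaluation at $x_0$, and $\Omega$ is an exterior algebra on $g$ generators. All generators have degree $3$ in the grading by $j$. Put
$$\overline R=R\otimes_S\mathbb C,\qquad R^\flat=R\otimes_{\mathbb C[t]}\mathbb C.$$
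The complex $\overline R_j$ is generated by the $R_i$ with $i\le j$, and conversely. Filtering $\Omega$ by degree shows that
$$R^\flat_j\ \text{ has a filtration with graded pieces }\ \overline R_{j-3k}\otimes\textstyle\bigwedge^k\mathbb C^g[k],\qquad 0\le k\le g.\tag{6.1}$$

For a kernel $K$, let $Y*K$ be the integral of $Y(E)\otimes K$ over $E$, and let $K*Z$ be the integral of $K\otimes Z(F)$ over $F$. We integrate over $\mathfrak B$ or $\mathfrak M$, according to where $Y$ or $Z$ is defined. Thus
$$(Y*R_j)(F)=\mathrm{Hom}(\operatorname{Sym}^j[F,E],Y).$$
For $Y$ in $\mathcal T$ or $D^b(\mathfrak M)$, the object $Y*R_j$ lies in $P^j$. Indeed, it is a summand of $R\Gamma(C^j,\eta\otimes F^{\boxtimes j})$ for a complex $\eta$ on $C^j$. The cohomology of $\eta\otimes\xi$ is finite-dimensional for every perfect $\xi$, so $\eta$ is perfect [BV].

**Proposition 6.1.**

(a) *We have $Y*\overline R_j=0$ for $Y\in P^{j-1}$, and $\overline R_j*Z=0$ for $Z\in Q^{j-1}$.*

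(b) *Suppose $Y\in P^j$ and $\mathrm{Hom}_{\mathfrak B}(P^{j-1},Y)=0$. Then $Y*\overline R_j\cong Y$, and $Y*\overline R_i=0$ for $i\ne j$.*

*Proof.* (a) The two assertions are exchanged by $(E,F)\mapsto(F^\vee,E^\vee)$. The first can be checked when $F$ is a sum of line bundles. We prove it by induction on the rank $r\le3$, allowing $F$ to have any determinant.

So put $\delta=\det E\otimes(\det F)^{-1}$, and let $\overline R^{(r)}$ be the algebra of functions on the derived zero locus of $\det:[F,E]\to R\Gamma(\delta)$. The claim is
$$R\Gamma(\mathfrak B_r,Y\otimes\overline R^{(r)}_j)=0\qquad\text{for }Y\in P^n,\ n<j.$$
We allow rational $n$. In rank one, define $P^n$ to be zero for $n<0$ and everything otherwise. The claim then holds because $\overline R^{(1)}=\mathbb C$. By the definition of weights,
$$Y\in P^n\quad\Longrightarrow\quad Y(L\oplus G)_w\in P^{((r-1)n-w)/r}\ \text{ on }\mathfrak B_{r-1}.\tag{6.2}$$

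Write $F=L\oplus F'$ and consider the summand of degree $j_1$ in $L$. Compute on the stack of pairs $s:L\to E$. The coefficient is $Y\otimes\chi^{-j_1}$, tensored with the functions of degree $j-j_1$ on the derived zero locus of $s\wedge\bigwedge^{r-1}\phi$, for $\phi\in[F',E]$.

On the $\ell$-th centre this equation factors as
$$[F',E]\to[F',G]\xrightarrow{\det}R\Gamma(\delta(-D))\to R\Gamma(\delta).$$
The functions on the fibre of the last map form an exterior algebra on $\ell$ generators. Each generator has degree $r-1$ in $\phi$ and weight $r-1$. So the functions on the zero locus are filtered by shifts of
$$\operatorname{Sym}^v([F',L(D)]^\vee)\otimes\overline R^{(r-1)}_{j'}\otimes\textstyle\bigwedge^i\mathbb C^\ell,\qquad j=j_1+v+j'+(r-1)i,\quad i\le\ell.$$

Let $Y'$ be the weight $w$ part of the product of $Y$ with the symmetric powers of $N$ and $U^\vee$ in (2.3). By (4.1), the bound (6.2) also holds for $Y'$. A piece can contribute only if its total weight is zero:
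$$w+j'+(r-1)(i-v-j_1-r\ell)=0.$$
Substituting this in (6.2) gives $Y'\in P^{n'}$, where
$$n'=j'-(r-1)\Big(\frac{j-n}{r}+\ell-i\Big).\tag{6.3}$$
Thus $n'<j'$, and the piece vanishes by induction.

(b) The vanishing for $i>j$ is (a). For $i<j$ the hypothesis gives $Y*R_i=0$, and hence $Y*\overline R_i=0$. It follows that $Y*R_j\cong Y*\overline R_j$. This object is right orthogonal to $P^{j-1}$, by the second part of (a).

Evaluation at the identity map of $F$ gives a morphism $Y*R_j\to Y$. We show that its cone lies in $P^{j-1}$. Being also right orthogonal to $P^{j-1}$, the cone is then zero.

Let $F=L_1\oplus L_2\oplus L_3$. We must show that the map on parts of $L_3$-weight $-j$,
$$R\Gamma\big(\mathfrak B,\operatorname{Sym}^j([L_1\oplus L_2,E]^\vee)\otimes Y\big)\longrightarrow Y(F)_{-j},\tag{6.4}$$
is an isomorphism. The symmetric power here is the summand of $\overline R_j$ of degree zero in $L_3$. Repeat the calculation in (a) for this summand. No exterior generators occur, so (6.3) holds with $i=0$ and $n=j$.

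The strata with $\ell>0$ therefore contribute nothing. For $\ell=0$ we have $n'=j'$. The same calculation in rank two, applied to each graded piece, then removes the locus where $L_2\to E/L_1$ vanishes somewhere.

So the left side of (6.4) can be computed on the locus where $L_1\oplus L_2\to E$ is a subbundle. This locus is the stack of extensions of $L_3$ by $L_1\oplus L_2$. Its linear coordinates have $L_3$-weight $3$, while $Y$ has weights $\ge-j$. The part of weight $-j$ is therefore $Y(F)_{-j}$, by restriction to the split extension. ∎

**Theorem 6.2.** *Let $X,X'\in D^b(\mathfrak M)$ and $n\in\mathbb Z$. Suppose that on $\mathfrak M$*

- *$\mathrm{Hom}(T,X)=0$ for all $T$ in $P^n$, $\mathcal LP^{3\gamma}$ and $\mathcal L^2Q^{3\gamma-1}$;*
- *$\mathrm{Hom}(X',T)=0$ for all $T$ in $\mathcal L^{-1}P^{3\gamma}$, $\mathcal L^{-2}Q^{3\gamma-1}$ and $\mathcal L^{-3}Q^{6\gamma-1-n}$.*

*Then $\mathrm{Hom}(X',X)=0$.*

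*Proof.* For a kernel $K$ write $h(K)=\mathrm{Hom}_{\mathfrak M}(X',X*K)$. The hypothesis on $P^n$ gives $h(\overline R_j)=0$ for $j\le n$.

*Step 1: $h(R^\flat_j)=0$ for $j\ge n+1+3g$.*

A nonzero map between stable bundles of the same slope is an isomorphism. So over $\mathfrak M\times\mathfrak M$, the function $t$ is invertible off the zero section. By (2.2), $R^\flat_j$ is generated there by
$$(\mathcal L^{-3}\boxtimes\mathcal L^{-3})\otimes\operatorname{Sym}^i[F,E],\qquad i\in\{9\gamma-j,\ 9\gamma-j+3\}.$$
For $j\ge n+1+3g$ we have $i\le6\gamma-1-n$, and the last hypothesis applies. We also see that $R^\flat_j$ vanishes on $\mathfrak M\times\mathfrak M$ when $j>9\gamma+3$.

*Step 2: $h(\overline R_j)=0$ for $j>9\gamma+3$.*

Consider the tautological object
$$Z=(X*R^\flat_{j+3g})\otimes(R^\flat_j*X'^\vee)\quad\text{on }\mathfrak B.$$
By Proposition 6.1(a), each $X*\overline R_i$ satisfies the hypothesis of Proposition 6.1(b) with index $i$. The filtrations (6.1) of $R^\flat_{j+3g}$ and $R^\flat_j$ have only $\overline R_j$ in common, and it occurs once in each. Hence
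$$R\Gamma(\mathfrak B,Z)=\mathrm{Hom}_{\mathfrak M}\big(X',(X*R^\flat_{j+3g})*R^\flat_j\big)\cong h(\overline R_j)[g].$$
By Step 1, $Z|_{\mathfrak M}=0$. By Lemma 3.1(a), it suffices to check $(*_0)$ for $Z$ at each separated $F=L\oplus G$.

The fibre of any $X*R_i$ at $F$ is a sum of spaces $\mathrm{Hom}(T_1,X)$ of weight $w_1=2u-v$, where
$$T_1=\operatorname{Sym}^u[L,E]\otimes\operatorname{Sym}^v[G,E].$$
The fibre of any $R_i*X'^\vee$ is a sum of spaces $\mathrm{Hom}(X',T_2)$ of weight $w_2=v'-2u'$, where
$$T_2=\operatorname{Sym}^{u'}([E,L]^\vee)\otimes\operatorname{Sym}^{v'}([E,G]^\vee).$$

If $c>0$, then $[L,E][1]$ and $[E,G][1]$ are vector bundles on $\mathfrak M$, of ranks $3\gamma+c$ and $6\gamma+c$. By (2.2),
$$T_1\in\mathcal LP^{6\gamma+2c-w_1},\qquad T_2\in\mathcal L^{-2}Q^{6\gamma+c-w_2}.$$
The hypotheses leave only weights with $w_1<3\gamma+2c$ and $w_2\le3\gamma+c$.

If $c<0$, then $[G,E][1]$ and $[E,L][1]$ are vector bundles, of ranks $6\gamma+|c|$ and $3\gamma+|c|$. Thus
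$$T_1\in\mathcal L^2Q^{6\gamma+|c|+w_1},\qquad T_2\in\mathcal L^{-1}P^{6\gamma+2|c|+w_2}.$$
The hypotheses leave only $-w_1\le3\gamma+|c|$ and $-w_2<3\gamma+2|c|$.

In both cases $\varepsilon(w_1+w_2)<6\gamma+3|c|$, as required.

*Step 3: conclusion.*

Suppose some $h(\overline R_j)$ is nonzero. By Step 2 there is a largest such $j$, and it satisfies $j\ge n+1$. Then (6.1) gives $h(R^\flat_{j+3g})\cong h(\overline R_j)[g]\ne0$, contradicting Step 1.

So every $h(\overline R_j)$ vanishes, and therefore $h(R)=0$. The derived fibre of $\det$ over $1$ is the stack of determinant-preserving isomorphisms $F\to E$, which is the diagonal of $\mathfrak M$. Let $\mathbb C_1$ be the $S$-module given by evaluation at $1$. Then
$$\mathrm{Hom}(X',X)=h(R\otimes_S\mathbb C_1)=h(R)\otimes_S\mathbb C_1=0.\qquad∎$$

## 7. Fullness

To apply Theorem 6.2 we must express its test objects in terms of the $\mathcal A_j$. Put
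$$\varphi(Y)=R\Gamma(\mathfrak M,\mathcal L^{-3}Y),\qquad \mathcal Z=\{Y\in P^{3\gamma-1}:\ \varphi(Y\otimes Q^{3\gamma})=0\}.$$

**Lemma 7.1.** *Let $Y\in\mathcal Z$ have largest torus weight $\lambda$ and leading term $\xi$, and suppose $q(\lambda)\ge3\gamma$. Then $\xi$ is generated by the $J_c$ with $0<c<3x$.*

*Proof.* Put $\pi=(2\gamma,2\gamma)$. We first determine $\varphi\circ\Delta_\pi$.

By Lemma 3.1(c), $\varphi$ kills $\operatorname{im}\Delta_\mu$ if $p(\mu)<6\gamma$ or $q(\mu)<6\gamma$. In particular it kills $\mathcal T_{<\pi}$. The other dominant weights with $p(\mu)\le6\gamma$ are
$$\mu_i=(2\gamma+2i,\,2\gamma-i),\qquad 0\le i\le2\gamma.$$
For $\mu_i$ we have $x=\gamma+2i$ and $a=3\gamma+3i$. By Lemmas 5.1 and 3.1(c), $\varphi$ kills $\Delta_{\mu_i}(J_c)$ and $\nabla_{\mu_i}(J_{3x-c})$ for $0<c\le a$. These cover all indices in $(0,3x)$. For $i>0$ we have $x>\gamma$, so these $J_c$ generate $D^b(C_{\mu_i})$. If $\varphi\circ\Delta_\pi$ were zero, induction on $i$ would give $\varphi(P^{6\gamma})=0$.

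That is impossible. Apply Theorem 6.2 with $X=X'=\mathcal O$ and $n=-1$. By Lemmas 3.1 and 2.1, all hypotheses hold except possibly the last. Since $\mathrm{Hom}(\mathcal O,\mathcal O)\ne0$, we get $\varphi(Q^{6\gamma})\ne0$. By the mirror symmetry, $\varphi(P^{6\gamma})\ne0$.

Thus $\varphi(\Delta_\pi\zeta)=\mathrm{Hom}(\zeta,\kappa)^\vee$ for a nonzero $\kappa\in D^b(C_\pi)$. By the case $i=0$, this $\kappa$ is right orthogonal to the $J_c$ with $0<c<3\gamma$. It is also right orthogonal to their mirrors on the second factor. Put $e=\lfloor-d/3\rfloor$. By (5.1), $\kappa$ is a nonzero sum of shifts of
$$\mathcal O_{|K_C|}(e-\gamma)\boxtimes\mathcal O_{|K_C|}(e')$$
for a fixed integer $e'$.

Now consider $Y$. Since $p(\lambda)<3\gamma\le q(\lambda)$, we have $k_2<\gamma<k_1$. If $k_1>2\gamma$, the assertion is immediate from (5.1). Otherwise put $\lambda'=\pi-\lambda$, so that $q(\lambda')\le3\gamma$. For all $\xi'\in D^b(C_{\lambda'})$, the product rule for leading terms gives
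$$0=\varphi(Y\otimes\Delta_{\lambda'}\xi')^\vee=\mathrm{Hom}(\xi\boxtimes\xi',\operatorname{add}^!\kappa).$$
So the Fourier–Mukai transform of $\xi^\vee$ with kernel $\operatorname{add}^!\kappa$ vanishes.

The map $\operatorname{add}$ is finite and flat. Hence this kernel is a sum of shifts of an exterior product of two kernels from (5.1), up to line bundles. On the second factor it gives a fully faithful functor $D^b(C_{k_2})\to D^b(C_{2\gamma-k_2})$. So the transform on the first factor already kills $\xi^\vee$.

On $C_{k_1}$, the relative dualizing sheaf contributes $\mathcal O(\gamma-x)$, where now $x=k_1-\gamma$. The first kernel is therefore that of $\Sigma_{e-x}$, up to a line bundle from $C_{\gamma-x}$. Thus $\xi$ is left orthogonal to $\Sigma_{e-x}\boxtimes D^b(C_{k_2})$. By (5.1), this is the assertion. ∎

Write $\mathcal A_{[u,v]}=\langle\mathcal A_u,\dots,\mathcal A_v\rangle$. For $v-u\le5$ it is admissible, by Proposition 5.3.

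**Proposition 7.2.** *On $\mathfrak M$ we have*
$$\mathcal L^jP^{3\gamma}\subset\mathcal A_{[j-2,j+2]}\ \text{ for } j\equiv-1,0,1,\qquad \mathcal L^jQ^{3\gamma-1}\subset\mathcal A_{[j-1,j+1]}\ \text{ for } j\equiv2,3,4\pmod 6.$$

*Proof.* First we collect what Lemma 5.1 says when $p(\lambda)\le3\gamma$.

For rising pieces $\nu\le p(\lambda)$, with equality only if $c=a$. For falling pieces $\nu<p(\lambda)$. In both cases $\nu<3\gamma$, since $p(\lambda)=3\gamma$ forces $3\mid a$. Also $B\cong\mathcal L^{\mp1}A$ on $\mathfrak M$ with $A\in P^{3\gamma}$, so $B\in\sigma\mathcal Z$ by Lemma 3.1(c). The weight bounds now give:

- **(R)** A rising piece lies in $\mathcal W^-$. On $\mathfrak M$ its spanning objects are generated by objects $\mathcal LB$ with $B\in\sigma\mathcal Z\cap Q^{p(\lambda)}$. If $p(\lambda)<3\gamma$, then $B\in\mathcal W^+$.
- **(F)** A falling piece lies in $\mathcal W^+$. On $\mathfrak M$ its spanning objects are generated by objects $\mathcal L^{-1}B$ with $B\in\sigma\mathcal Z\cap Q^{p(\lambda)-1}\cap\mathcal W^-$.

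If $p(\lambda)<3\gamma$, all three kinds of pieces lie in $\mathcal Z$, by Lemmas 5.1 and 3.1(c). So do the *inner blocks*, by which we mean the categories $\operatorname{im}\Delta_\lambda$ with $p(\lambda),q(\lambda)<3\gamma$. By definition, every $\mathcal H_j$ contains the inner blocks, the middle pieces and the mirrors of the middle pieces. This property is symmetric under $\sigma$.

We prove the following statements and their mirror versions, for all $j$, by induction on $n\le3\gamma-1$:
$$(+)_n:\quad \mathcal L^j(\mathcal Z\cap P^n\cap\mathcal W^+)\subset\mathcal A_{[j-1,j]},$$
$$(-)_n:\quad \mathcal L^j(\mathcal Z\cap P^n\cap\mathcal W^-)\subset\mathcal A_{[j,j+1]}.$$
They are trivial for $n<0$.

For $(+)_n$, the falling pieces with $p(\lambda)\le n$ satisfy the conclusion, by (F) and the mirror of $(-)_{n-1}$. For a general $Y$, induct on its largest torus weight $\lambda$, and let $\xi$ be its leading term.

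If $q(\lambda)<3\gamma$, take the cone of $\Delta_\lambda\xi\to Y$. Otherwise Lemmas 7.1 and 5.2(b) give a triangle $\xi_m\to\xi\to\xi_f$, where $\xi_m$ is generated by middle $J_c$ and $\xi_f$ by falling $J_c$. Take the cone $Y'$ of $\Delta_\lambda\xi_m\to Y$, and then the fibre of $Y'\to\nabla_\lambda\xi_f$. In either case the result lies in $\mathcal Z\cap P^n\cap\mathcal W^+\cap\mathcal T_{<\lambda}$, and the objects removed satisfy the conclusion. This proves $(+)_n$.

For $(-)_n$, the rising pieces with $p(\lambda)\le n$ satisfy the conclusion, by (R) and the mirror of $(+)_n$. For a general $Y$, Lemmas 7.1 and 5.2(b) show that $\Delta_\lambda\xi$ is in an inner block or is generated by middle and rising pieces. Take the cone of $\Delta_\lambda\xi\to Y$ and induct on $\lambda$.

In particular, all rising and falling pieces with $p(\lambda)<3\gamma$, and their mirrors, lie in $\mathcal A_{[j-1,j+1]}$ after twisting by $\mathcal L^j$. Lemma 7.1 and induction on the largest weight then give
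$$\mathcal L^j\mathcal Z,\ \ \mathcal L^j\sigma\mathcal Z\ \subset\ \mathcal A_{[j-1,j+1]}.$$
By (R) and (F), the rising and falling pieces with $p(\lambda)=3\gamma$ lie in $\mathcal A_{[j-2,j+2]}$ after the same twist.

Finally, (5.3) and induction show that $P^n$, for $n\in\{3\gamma-1,3\gamma\}$, is generated by $\mathcal K^n$ and the rising and falling pieces with $p(\lambda)\le n$. This statement and its mirror give the proposition. ∎

**Theorem 7.3.** $D^b(\mathfrak M)=\langle\mathcal A_{-2},\mathcal A_{-1},\mathcal A_0,\mathcal A_1,\mathcal A_2,\mathcal A_3\rangle$.

*Proof.* Suppose $\mathrm{Hom}(\mathcal A_{[-2,3]},X)=0$. By admissibility there is a triangle
$$X'\to X\to A,\qquad A\in\mathcal A_{[-2,1]},\qquad \mathrm{Hom}(X',\mathcal A_{[-2,1]})=0.$$
Since $\mathrm{Hom}(A,X)=0$, we have $\mathrm{Hom}(X',X)=\mathrm{Hom}(X,X)$.

Serre duality gives $\mathrm{Hom}(X,\mathcal A_{[-4,-3]})=0$, because $\mathcal L^6\mathcal A_{[-4,-3]}=\mathcal A_{[2,3]}$. Proposition 5.3 gives $\mathrm{Hom}(A,\mathcal A_{[-4,-3]})=0$. Hence $\mathrm{Hom}(X',\mathcal A_{[-4,1]})=0$.

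By Proposition 7.2, the pair $X,X'$ satisfies the hypotheses of Theorem 6.2 with $n=3\gamma$. So $\mathrm{Hom}(X,X)=0$, and $X=0$. ∎

## 8. Proof of Theorem 1

The category $D^b(\mathfrak M)$ is the orthogonal sum of its three $\mu_3$-weight parts, and the part of weight zero is $D^b(M_3)$. Each component of $\mathcal H_j$ has a single $\mu_3$-weight, and $\mathcal L$ has weight $-d\not\equiv0\pmod3$. So exactly one of any three consecutive twists of a component descends to $M_3$. By Theorem 7.3, the components of $D^b(M_3)$ are those of $\mathcal H_0$ together with those of $\mathcal H_3$. We count them using (5.1) and (5.2). No weight involved has both $k_1>\gamma$ and $k_2>\gamma$.

**Products of symmetric powers.** There is one component
$$D^b\big(C_{\gamma-|k_1-\gamma|}\times C_{\gamma-|k_2-\gamma|}\big)$$
in $\mathcal H_0$ for each $\lambda\in[0,2\gamma]^2$ with $p(\lambda)\le3\gamma$. There is one in $\mathcal H_3$ for each $\lambda\in[0,2\gamma]^2$ with $q(\lambda)<3\gamma$. The involution $(k_1,k_2)\mapsto(2\gamma-k_2,2\gamma-k_1)$ maps the second set onto the complement of the first, and it preserves the product up to isomorphism. This gives the first family in Theorem 1.

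**Jacobian components.** In either $\mathcal H_0$ or $\mathcal H_3$, the copies of $D^b(\operatorname{Jac}C\times C_{\gamma-m})$ correspond to the integer pairs $(x,c)$ with
$$0<c<3x,\qquad 2x-m<c\le x+m,\qquad 3\nmid c.$$
The residue $c\equiv-d$ accounts for the $J_c$ at $\lambda=(\gamma+x,\gamma-m)$, and $c\equiv d$ accounts for their mirrors. The inequalities force $m\ge1$.

Substitute $u=m+x-c$ and $v=m+c-2x$. The conditions become
$$u\ge0,\qquad v\ge1,\qquad 3\min(u,v)+2|u-v|<3m,\qquad 3\nmid u-v.$$
As $|u-v|$ runs through $1,2,4,5,\dots$, the integer $s=\lfloor2|u-v|/3\rfloor$ runs through $0,1,2,3,\dots$. For each $s<m$ there are $m-s$ choices of $\min(u,v)$. There are two orderings of $u$ and $v$, and the single pair with $v=0$ is excluded. The number of solutions is therefore
$$\sum_{s=0}^{m-1}\big(2(m-s)-1\big)=m^2.$$
The two categories together give $2m^2$ copies. This proves Theorem 1. ∎
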